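\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\leg}[3]{\left(\frac{#1}{#2}\right)_{\!#3}}
\DeclareMathOperator{\Char}{char}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\SL}{SL}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\step}[2]{\par\medbreak\noindent\textbf{Step #1.} \emph{#2}\ }
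\renewcommand{\thesubsection}{\thesection\Alph{subsection}}

\begin{document}

\title{Bounded elementary generation of $\SL_2$: the exact bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cO_S$ be a ring of $S$-integers in a global field, with $|S|\ge 2$. We determine the least number $\nu$ such that each matrix in $\SL_2(\cO_S)$ is a product of $\nu$ elementary matrices: $\nu=6$ if $\cO_S$ is the ring of integers of a totally imaginary number field, and $\nu=5$ in all other cases. In the first case, a power residue symbol decides which matrices need six factors. For number fields, the proofs use only class field theory and Chebotarev's Density Theorem.
\end{abstract}

\maketitle

\section{Introduction and statement of the results}\label{S:Intro}

Fix a global field $K$ and a nonempty finite set $S$ of places of $K$ that includes all archimedean places, and let
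\[
\cO_S=\{\,a\in K \mid v(a)\ge 0 \text{ for all } v\notin S\,\}.
\]
We write $U^+$ and $U^-$ for the groups of upper and lower unitriangular matrices in $\SL_2(\cO_S)$, and call their elements \emph{elementary matrices}. Let $\nu(\cO_S)$ be the least $\nu$ such that every element of $\SL_2(\cO_S)$ is a product of at most $\nu$ elementary matrices. As in \cite{BMS}, the ring $\cO_S$ is said to be \emph{totally imaginary} if all places in $S$ are complex. This means that $K$ is a totally imaginary number field and $\cO_S$ is its ring of integers $\cO_K$. Our main result computes $\nu(\cO_S)$.

\begin{thm}\label{T:1}
Suppose that $|S|\ge 2$.
\begin{enumerate}[label=\upshape(\arabic*)]
\item If $\cO_S$ is not totally imaginary, then $\SL_2(\cO_S)=U^-U^+U^-U^+U^-$, and $\nu(\cO_S)=5$.
\item If $\cO_S$ is totally imaginary, then $\SL_2(\cO_S)=U^-U^+U^-U^+U^-U^+$, and $\nu(\cO_S)=6$.
\end{enumerate}
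\end{thm}

For $|S|=1$ there is no finite bound \cite[Proposition 3.1]{KMR}, so $\nu(\cO_S)$ is now known for all $K$ and $S$. The two cases of the theorem are those in Serre's solution of the congruence subgroup problem for $\SL_2$ \cite{Se}. Thus five factors suffice exactly when the congruence kernel is trivial.

In the second case we can also say which matrices require six factors. Put
\[
\cP=U^-U^+U^-U^+U^- .
\]
A matrix is a product of at most five elementaries if and only if it or its transpose lies in $\cP$, so it is enough to describe $\cP$. Let $\mu$ be the number of roots of unity in $K$. In Definition~\ref{D:m} we attach to each coprime pair $(a,b)$ a divisor $m(a,b)$ of $\mu$, which depends only on the residues of $a$ and $b$ modulo $\mu^3$.

\begin{thm}\label{T:2}
Suppose that $\cO_S$ is totally imaginary and $|S|\ge2$. Let $(a,b)$ be the first row of $A\in\SL_2(\cO_S)$, and let $m=m(a,b)$. Then
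\[
A\in\cP \quad\Longleftrightarrow\quad \leg{b}{a}{m}=1 .
\]
If $A\equiv I\pmod{\mu^3}$, then $A$ is a product of five elementary matrices if and only if $\leg{b}{a}{\mu}=1$.
\end{thm}

We now review the earlier work; a fuller history can be found in \cite{KMR}. For number fields, Cooke and Weinberger \cite{CW} obtained $\nu(\cO_S)\le 9$ from the Generalized Riemann Hypothesis (GRH), by way of Artin's primitive root conjecture. Carter, Keller and Paige showed unconditionally that $\nu(\cO_S)$ is finite (see \cite{Mor}), Vsemirnov \cite{Vs} proved that $\nu(\Z[1/p])\le5$, and Morgan, Rapinchuk and Sury \cite{MRS} proved the bound $9$ without GRH. For function fields, Queen \cite{Q} obtained the bound $5$ when $S$ contains a place of degree one. The closest predecessor of this paper is the work of Kunyavski\u{\i}, Morris and Rapinchuk \cite{KMR}, where it is shown that $\nu(\cO_S)\le7$ for every global field whenever $|S|\ge2$; the case of characteristic zero is credited there to A.~Morgan. They leave open whether the best general bound is $5$, $6$ or $7$. By Theorem~\ref{T:1}, it is $6$.

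Under GRH, Jordan and Zaytman \cite{JZ} proved that $\nu(\cO_S)\le5$ if the number field $K$ has a real place, that $\nu(\cO_S)\le6$ if $S$ contains a finite place, and that $\nu(\cO_S)\le7$ in general. A proof of the Riemann hypothesis for all Dedekind zeta functions has very recently been announced \cite{OAI}; granting it, these three bounds hold unconditionally. Theorem~\ref{T:1} lowers the second and the third to their exact values and gives an algebraic proof of the first. We make no use of \cite{OAI}. As for lower bounds, the inequality $\nu\ge5$ was known for particular rings such as $\Z[1/p]$ (see \cite{Vs}, \cite[\S5]{MRS} and \cite[\S3]{KMR}), and the case of a general $\cO_S$ was left unsettled in \cite{KMR}. We know of no earlier example with $|S|\ge2$ in which five factors do not suffice.

Let us describe the method and its sources. The proofs in \cite{CW,MRS,JZ,KMR} transform the first row of a matrix until one of its entries is a unit. However, a row $(c,x)$ can be taken to $(1,0)$ in two steps as soon as $x$ divides $c-1$. This observation appears in \cite[Lemma 3.2]{KMR}, where it serves to study products of four elementaries. We use it for the upper bound, and look for a chain
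\begin{equation}\label{E:chain}
(a,b)\ \Rightarrow\ (c,b)\ \Rightarrow\ (c,x)\ \Rightarrow\ (1,x)\ \Rightarrow\ (1,0).
\end{equation}
In characteristic zero we take $c=\pi^t$, where $\pi\equiv a\pmod b$ generates a prime of degree one. The point of this choice, which we borrow from \cite{MRS}, is that the powers of a unit $u$ of infinite order have bounded index modulo $\pi^t$ as $t$ grows. Hence an element $z$ that is $\pi$-adically close to $b$ can be fixed \emph{before} $t$, and some $x=zu^n$ will still be congruent to $b$ modulo $\pi^t$. We then choose $t$ so that $\pi^t\equiv a\pmod b$ and $\pi^t\equiv1\pmod z$. The use of auxiliary primes to make two multiplicative orders coprime, and of a noncomplex place to avoid reciprocity constraints, goes back to \cite{BMS} (see also \cite{CK,MRS,JZ}). In positive characteristic we rely, as does \cite{KMR}, on a theorem of Lenstra \cite{Len}. The obstruction in Theorem~\ref{T:2} is a form of the character of Kubota \cite{Ku} and Bass, Milnor and Serre \cite{BMS}.

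The paper is organized as follows. Section~\ref{S:prelim} collects notation and facts from class field theory. Section~\ref{S:Opt} proves the lower bounds in Theorem~\ref{T:1} and the necessity of the condition in Theorem~\ref{T:2}. Section~\ref{S:Pos} treats function fields, and Sections~\ref{S:setting} and~\ref{S:Zero} treat number fields. Section~\ref{S:Chev} records a consequence for Chevalley groups.

\section{Notations, power residue symbols and ray class fields}\label{S:prelim}

\subsection{Notations}
A \emph{prime} of $\cO_S$ is a nonzero prime ideal $\fp$; we identify it with the corresponding place $v_\fp\notin S$. A \emph{prime element} is a generator of a prime. For a nonarchimedean place $v$, the completion $K_v$ has valuation ring $\cO_v$ and maximal ideal $\fp_v$, and $v(K_v^\times)=\Z$. For nonzero $b\in\cO_S$ we put $\phi(b)=|(\cO_S/b\cO_S)^\times|$. For an integer $n\ge1$ and a prime number $\ell$, the largest power of $\ell$ dividing $n$ is written $n_\ell$. The symbol $\zeta_n$ stands for a primitive $n$-th root of unity. If $F/K$ is a finite abelian extension and $\fa$ is a fractional ideal of $\cO_S$ involving only primes unramified in $F$, then $(\fa,F/K)\in\Gal(F/K)$ is the Artin symbol.

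\subsection{Power residue symbols}\label{SS:PRS}
Let $n\mid\mu$. If a prime $\fp$ divides neither $n$ nor $y\in\cO_S$, then $\leg{y}{\fp}{n}$ is the $n$-th root of unity congruent to $y^{(q-1)/n}$ modulo $\fp$, where $q=|\cO_S/\fp|$. For nonzero $c\in\cO_S$ prime to $n$ and to $y$, we put
\[
\leg{y}{c}{n}=\prod_{\fp\mid c}\leg{y}{\fp}{n}^{v_\fp(c)} .
\]
This is multiplicative in $y$ and depends only on $y$ modulo $c$. It equals $1$ if $c$ is a unit. For $n=1$ the symbol is always understood to be $1$. We denote by $(y,z)_{v,n}$ the Hilbert symbol of degree $n$ on $K_v^\times$, normalized as in (ii) below. The first three of the following facts are standard; see \cite[Ch.~XII]{AT} or the appendix to \cite[Ch.~I]{BMS}.

\begin{enumerate}[label=\upshape(\roman*)]
\item The Hilbert symbol is bimultiplicative and skew-symmetric. It is trivial if $y$ is an $n$-th power in $K_v$, and $(y,1-y)_{v,n}=1$ for $y\ne0,1$.

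\item If $v$ is nonarchimedean and $K_v(\sqrt[n]{y})/K_v$ is unramified, with Frobenius automorphism $\varphi$, then
$(y,z)_{v,n}=\bigl(\varphi(\sqrt[n]{y})/\sqrt[n]{y}\bigr)^{v(z)}$.
If $v=v_\fp$ and $\fp$ divides neither $n$ nor $y\in\cO_S$, this equals $\leg{y}{\fp}{n}^{v(z)}$.

\item (Reciprocity Law) For $y,z\in K^\times$ one has $\prod_v (y,z)_{v,n}=1$.

\item If $K$ is a number field and $v\mid\mu$, then $1+\mu^3\cO_v\subset(\cO_v^\times)^\mu$. This follows from Hensel's Lemma.

\item If $K$ is a number field, $\ell$ is a prime divisor of $\mu$, and $v\mid\ell$, then $K_v(\sqrt[\ell]{y})/K_v$ is ramified for some $y\in\cO_v^\times$. Indeed, $\cO_v^\times/(\cO_v^\times)^\ell$ has order $\ell^{1+[K_v:\Q_\ell]}>\ell$, whereas by Kummer theory only $\ell$ classes in $K_v^\times/(K_v^\times)^\ell$ give unramified extensions.
\end{enumerate}

\subsection{Ray class fields}\label{SS:Ray}
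Let $\fm$ be a nonzero ideal of $\cO_S$. Consider the group of fractional ideals of $\cO_S$ prime to $\fm$, modulo the ideals $y\cO_S$ with $y\in K^\times$ and $y\in 1+\fm\cO_v$ for all $v\mid\fm$. (No condition is imposed at the places of $S$.) This group is finite. By class field theory, the Artin symbol identifies it with $\Gal(H_\fm/K)$ for a finite abelian extension $H_\fm/K$. The primes not dividing $\fm$ are unramified in $H_\fm$, and \emph{all places of $S$ split completely in $H_\fm$}. If a nonzero ideal $\fa\subset\cO_S$ and a nonzero element $y\in\cO_S$ are prime to $\fm$, then
\begin{equation}\label{E:ray}
(\fa,H_\fm/K)=(y\cO_S,H_\fm/K)\quad\Longrightarrow\quad \fa=z\cO_S \ \text{ for some } z\equiv y \pmod{\fm}.
\end{equation}

Following \cite{MRS}, we call a prime $\fp$ of a number field \emph{$\Q$-split} if its completion is $\Q_p$ with $p$ odd. We will use Dirichlet's Theorem in the following form (cf.\ \cite[(A.10)]{BMS} and \cite[Theorem 3.3]{MRS}).

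\begin{lemma}\label{L:Dir}
Let $a\in\cO_S$ be prime to a nonzero ideal $\fm$, and let $y_v\in K_v^\times$ be given for each $v\in S$. Then infinitely many primes of $\cO_S$ have a generator $\pi$ with $\pi\equiv a\pmod\fm$ and $\pi\in y_v(K_v^\times)^\mu$ for all $v\in S$. If $K$ is a number field, then infinitely many of these primes are $\Q$-split.
\end{lemma}

\begin{proof}
In the idele group $J$ of $K$, consider the open subgroup
\[
\Omega=\prod_{v\in S}(K_v^\times)^\mu\times\prod_{v\notin S}\bigl(\cO_v^\times\cap(1+\fm\cO_v)\bigr).
\]
The group $J/K^\times\Omega$ is finite. Let $j$ be the idele with components $y_v$ for $v\in S$, $a$ for $v\mid\fm$, and $1$ elsewhere. For $\fp\nmid\fm$, let $r_\fp$ be an idele with a uniformizer at $\fp$ and $1$ elsewhere. By class field theory and Chebotarev's Density Theorem, the primes $\fp$ with $r_\fp j\in K^\times\Omega$ have positive Dirichlet density. For such $\fp$, any $\pi\in K^\times\cap r_\fp j\,\Omega$ is a generator of the required kind. In a number field, the primes that are not $\Q$-split have density zero.
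\end{proof}

\section{On the lower bounds in Theorem \ref{T:1}}\label{S:Opt}

\subsection{Products of four and of five elementaries}
The first part of the next lemma is \cite[Lemma 3.2]{KMR}.

\begin{lemma}\label{L:crit}
Let $(a,b)$ be the first row of $A\in\SL_2(\cO_S)$.
\begin{enumerate}[label=\upshape(\arabic*)]
\item $A\in U^-U^+U^-U^+$ if and only if $b$ is congruent modulo $a$ to a divisor of $a-1$.
\item $A\in\cP$ if and only if there are $c,x\in\cO_S$ such that
\begin{equation}\label{E:crit}
c\equiv a \pmod{b},\qquad x\equiv b\pmod{c},\qquad c\equiv1\pmod{x}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Right multiplication by an element of $U^-$ adds an arbitrary multiple of the second entry of a row to the first entry, and $U^+$ does the reverse. Moreover, $U^-$ is the set of all matrices in $\SL_2(\cO_S)$ with first row $(1,0)$. So $A\in\cP$ if and only if $(1,0)\in(a,b)\,U^-U^+U^-U^+$. The last of these four operations leaves the first entry unchanged. The condition therefore says that a chain \eqref{E:chain} exists, and this is \eqref{E:crit}. For (1), omit the first operation, that is, take $c=a$.
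\end{proof}

If $b=0$, then $a$ is a unit and \eqref{E:crit} holds with $c=a$ and $x=1$. So in proving that $A\in\cP$ we may always assume that $b\neq0$.

\subsection{Four elementaries never suffice}

\begin{prop}\label{P:five}
For every $K$ and $S$, some matrix in $\SL_2(\cO_S)$ is not a product of four elementary matrices.
\end{prop}

\begin{proof}
Fix a prime number $\ell\ne\Char K$. As $\cO_S^\times$ is finitely generated, adjoining to $K$ all $\ell$-th roots of all units gives a finite Galois extension. Let $\fr\nmid\ell$ be a prime that splits completely in it. Then $\ell$ divides $|(\cO_S/\fr)^\times|$, and every unit is an $\ell$-th power modulo $\fr$. By Lemma~\ref{L:Dir}, there is a prime element $b\notin\fr$ which is not congruent to a unit modulo $\fr$ and satisfies $|\cO_S/b\cO_S|>2$.

Choose $a_0,d_0\in\cO_S$ with $a_0d_0\equiv1$ and $a_0\not\equiv1\pmod b$; then also $d_0\not\equiv1\pmod b$. By Lemma~\ref{L:Dir}, there are prime elements $\pi_1,\pi_2$ with
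\[
\pi_1\equiv a_0-1\pmod b,\qquad \pi_2\equiv d_0-1\pmod b,\qquad \pi_1\equiv\pi_2\equiv-1\pmod{\fr}.
\]
Put $a=1+\pi_1$ and $d=1+\pi_2$. Then $a,d\in\fr$, and
\[
A=\begin{pmatrix}a&b\\(ad-1)/b&d\end{pmatrix}\in\SL_2(\cO_S).
\]
Every divisor of $a-1=\pi_1$ has the form $w$ or $w\pi_1$ with $w\in\cO_S^\times$, so it is congruent to a unit modulo $\fr$. Since $a\in\fr$, no such divisor is congruent to $b$ modulo $a$. Hence $A\notin U^-U^+U^-U^+$ by Lemma~\ref{L:crit}(1). The same reasoning applies to $A^{-1}$, whose first row is $(d,-b)$, and shows that $A\notin U^+U^-U^+U^-$.
\end{proof}

\subsection{Five elementaries do not suffice in the totally imaginary case}\label{SS:six}
Throughout this subsection, $\cO_S=\cO_K$ is totally imaginary.

\begin{definition}\label{D:m}
Let $n\mid\mu$, and let $v$ be a finite place. A unit $y\in\cO_v^\times$ is \emph{$n$-admissible} (at $v$) if the extension $K_v(\sqrt[n]{y})/K_v$ is unramified, and is moreover trivial in case $y\equiv1\pmod{\fp_v}$. For coprime $a,b\in\cO_K$, we let $m(a,b)$ be the largest divisor $n$ of $\mu$ such that, for every finite place $v$, all elements of $(a+b\cO_v)\cap\cO_v^\times$ are $n$-admissible.
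\end{definition}

We list some immediate properties.
\begin{enumerate}[label=\upshape(\alph*)]
\item If $v\nmid n$, then every unit is $n$-admissible at $v$, by Hensel's Lemma.
\item An $n$-admissible unit is $n'$-admissible for all $n'\mid n$. A unit that is $n_\ell$-admissible for all prime numbers $\ell$ is $n$-admissible.
\item If $v\mid\mu$, then the $n$-admissibility of $y$ depends only on $y$ modulo $\mu^3\cO_v$, by \ref{SS:PRS}(iv). In particular, $m(a,b)=\mu$ if $(a,b)\equiv(1,0)\pmod{\mu^3}$.
\item Every prime of $\cO_K$ that divides $m(a,b)$ divides $b$. Indeed, if $v\nmid b$ then $a+b\cO_v=\cO_v$, and \ref{SS:PRS}(v) applies. In particular, $m(a,b)=1$ if $b$ is prime to $\mu$.
\end{enumerate}
Suppose that $m=m(a,b)>1$. By (d), any $c\in\cO_K$ with $c\equiv a\pmod b$ is nonzero and prime to $m$; in particular, $\leg{b}{a}{m}$ is defined. By definition, such a $c$ is $m$-admissible at every finite place $v\nmid c$. It therefore satisfies the hypotheses on $c$ in the next lemma, with $n=m$.

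\begin{lemma}\label{L:rec}
Let $n\mid\mu$, and let $c,y\in\cO_K$ be nonzero and coprime. Assume that $c$ is prime to $n$ and that $K(\sqrt[n]{c})/K$ is unramified at all primes not dividing $c$. Then
\[
\leg{y}{c}{n}=\prod_{v\mid y}(c,y)_{v,n}=\frac{\sigma(\sqrt[n]{c})}{\sqrt[n]{c}},\qquad\text{where }\ \sigma=\bigl(y\cO_K,\,K(\sqrt[n]{c})/K\bigr).
\]
\end{lemma}

\begin{proof}
The symbol $(c,y)_{v,n}$ is trivial at the archimedean places, because they are complex. By \ref{SS:PRS}(ii), it is also trivial at the finite places $v\nmid cy$. For $v=v_\fp$ dividing $c$, it equals $(y,c)_{v,n}^{-1}=\leg{y}{\fp}{n}^{-v(c)}$. The Reciprocity Law now gives the first equality, and \ref{SS:PRS}(ii) gives the second.
\end{proof}

\begin{lemma}\label{L:inv}
Let $a,b\in\cO_K$ be coprime, with $b\ne0$ and $m=m(a,b)>1$. If $c\equiv a\pmod b$, then $\leg{b}{c}{m}=\leg{b}{a}{m}$.
\end{lemma}

\begin{proof}
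By Lemma~\ref{L:rec}, it suffices to show that $(c/a,b)_{v,m}=1$ for each $v\mid b$. Note that $c/a$ lies in the multiplicative group $W=1+b\cO_v$. For $w\in W$, both $a$ and $aw$ are $m$-admissible, so $K_v(\sqrt[m]{w})/K_v$ is unramified. By \ref{SS:PRS}(ii), the symbol $(w,z)_{v,m}$ then depends on $z$ only through $v(z)$. If $w\notin1+b\fp_v$, then $v(1-w)=v(b)$, and hence
\[
(w,b)_{v,m}=(w,1-w)_{v,m}=1 .
\]
These elements $w$ form the complement of a proper subgroup of $W$, so they generate $W$. Thus $(w,b)_{v,m}=1$ for all $w\in W$.
\end{proof}

\begin{prop}\label{P:nec}
If $A\in\cP$ has first row $(a,b)$, and $m=m(a,b)$, then $\leg{b}{a}{m}=1$.
\end{prop}

\begin{proof}
We may assume that $m>1$ and $b\ne0$. Let $c,x$ be as in \eqref{E:crit}. By Lemma~\ref{L:inv},
\[
\leg{b}{a}{m}=\leg{b}{c}{m}=\leg{x}{c}{m}.
\]
If $x=0$, then $c=1$ and we are done. Otherwise, Lemma~\ref{L:rec} shows that the last symbol equals $\prod_{v\mid x}(c,x)_{v,m}$. For $v\mid x$, the element $c$ is $m$-admissible at $v$ and congruent to $1$ modulo $\fp_v$, so it is an $m$-th power in $K_v$. Hence every factor is $1$.
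\end{proof}

\begin{cor}\label{C:six}
Let $A\in\SL_2(\cO_K)$ have first row $(a,b)$, with $A\equiv I\pmod{\mu^3}$ and $\leg{b}{a}{\mu}\ne1$. Then $A$ is not a product of five elementary matrices. Such matrices exist, so $\nu(\cO_K)\ge6$.
\end{cor}

\begin{proof}
Let $(a,b')$ be the first row of the transpose of $A$. By (c), we have $m(a,b)=m(a,b')=\mu$. Also $bb'\equiv-1\pmod a$, and $\leg{-1}{a}{\mu}=1$ by Lemma~\ref{L:rec}. Hence $\leg{b'}{a}{\mu}=\leg{b}{a}{\mu}^{-1}\neq1$. By Proposition~\ref{P:nec}, neither $A$ nor its transpose lies in $\cP$.

To construct such a matrix, take a prime element $a\equiv1\pmod{\mu^3}$ and an element $b\equiv0\pmod{\mu^3}$ whose residue generates $(\cO_K/a\cO_K)^\times$. Then $\leg{b}{a}{\mu}$ has order $\mu\geq 2$. Choose $d,e\in\cO_K$ with $ad-\mu^3be=1$, and let the second row be $(\mu^3e,d)$.
\end{proof}

\begin{example}
Let $K=\Q(\zeta_5)$ and $\lambda=1-\zeta_5$. The matrix
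\[
\begin{pmatrix}17&8\lambda\\ 240/\lambda&113\end{pmatrix}\in\SL_2\bigl(\Z[\zeta_5]\bigr)
\]
is not a product of five elementaries. Indeed, let $b$ be either off-diagonal entry. For $v\mid 2$, the set $17+b\cO_v\subset1+8\cO_v$ consists of squares, so $m=m(17,b)$ is even. The prime $17$ is inert in $K$. The norm of $b$ is $8^4\cdot5$ or $240^4/5$, which is not a square modulo $17$. So $\leg{b}{17}{m}^{m/2}=\leg{b}{17}{2}=-1$, and Proposition~\ref{P:nec} excludes both the matrix and its transpose from $\cP$.
\end{example}

\section{Proof of Theorem \ref{T:1} in positive characteristic}\label{S:Pos}

In this section $\Char K=p>0$ and $|S|\ge2$.

\subsection{A consequence of Lenstra's theorem}
We need the following special case of \cite[Theorems 3.1 and 4.1]{Len}; see also \cite[Theorem 4.4]{KMR}. For function fields it is unconditional.

\begin{thm}[Lenstra]\label{T:Len}
Let $F/K$ be a finite abelian extension, let $\sigma\in\Gal(F/K)$, and let $k\ge1$ be prime to $p$. For a prime number $\ell\ne p$, let $L_\ell$ be the field obtained from $K$ by adjoining all roots of degree $\ell k_\ell$ of all elements of $\cO_S^\times$. Assume that $\cO_S^\times\not\subset(K^\times)^{\ell k_\ell}$ and $L_\ell\not\subset F$ for every such $\ell$. Then there are infinitely many primes $\fp$ such that $(\fp,F/K)=\sigma$ and the image of $\cO_S^\times$ in $(\cO_S/\fp)^\times$ has index dividing $k$.
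\end{thm}

\begin{cor}[{cf.\ \cite[Proposition 4.5]{KMR}}]\label{C:Len}
For every finite abelian extension $F/K$ and every $\sigma\in\Gal(F/K)$, there are infinitely many primes $\fp$ such that $(\fp,F/K)=\sigma$ and every $\mu$-th power in $(\cO_S/\fp)^\times$ is the residue of a unit.
\end{cor}

\begin{proof}
We check the hypotheses of Theorem~\ref{T:Len} for $k=\mu$. Let $n=\ell\mu_\ell$, and let $u$ generate an infinite cyclic direct factor of $\cO_S^\times$. Then $u^i\in(K^\times)^n$ only if $n\mid i$, which gives the first hypothesis. For the second, it suffices to show that $L_\ell/K$ is not abelian. Since $\zeta_n\notin K$, some $\rho\in\Gal(L_\ell/K)$ sends $\zeta_n$ to $\zeta_n^j$ with $j\not\equiv1\pmod n$. Let $\theta^n=u$. If $\Gal(L_\ell/K)$ were abelian, then each of its elements would multiply $\rho(\theta)$ and $\theta^j$ by the same root of unity, so $\rho(\theta)/\theta^j$ would lie in $K$. Taking $n$-th powers would give $u^{1-j}\in(K^\times)^n$, a contradiction.
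\end{proof}

\subsection{Conclusion of the proof}
Let $A\in\SL_2(\cO_S)$ have first row $(a,b)$ with $b\ne0$, and fix $v_0\in S$. By Lemma~\ref{L:Dir}, there is a prime element $z\equiv1\pmod b$ with $v_0(b/z)\equiv1\pmod\mu$. Choose $c_0\in\cO_S$ with
\[
c_0\equiv a\pmod b\qquad\text{and}\qquad c_0\equiv1\pmod z .
\]
Then $c_0$ is nonzero and prime to $\fm=bz\cO_S$.

The place $v_0$ is totally ramified in the cyclic extension $L=K(\sqrt[\mu]{b/z})$ and splits completely in $H_\fm$, so $L\cap H_\fm=K$. Hence some $\sigma\in\Gal(LH_\fm/K)$ is trivial on $L$ and equals $(c_0\cO_S,H_\fm/K)$ on $H_\fm$. Let $\fp\nmid\fm$ be a prime given by Corollary~\ref{C:Len} for this $\sigma$. By \eqref{E:ray}, we have $\fp=c\cO_S$ with $c\equiv c_0\pmod{\fm}$. Since $\fp$ splits completely in $L$, the residue of $b/z$ modulo $\fp$ is a $\mu$-th power. It is therefore the residue of some $w\in\cO_S^\times$.

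The elements $c$ and $x=zw$ satisfy \eqref{E:crit}, so $A\in\cP$. Together with Proposition~\ref{P:five}, this proves Theorem~\ref{T:1} for function fields. \qed

\section{Preparations for the proof in characteristic zero}\label{S:setting}

In this section and the next, $K$ is a number field and $|S|\ge2$. The first lemma isolates the property of $\Q$-split primes that is exploited in \cite{MRS}. What matters is that $k$ does not depend on $t$.

\begin{lemma}\label{L:level}
Let $\fp$ be a $\Q$-split prime of $\cO_S$. There is an integer $k\ge1$ with the following property. If $b,z\in\cO_S$ are prime to $\fp$ and $z\equiv b\pmod{\fp^k}$, then for every $t\ge1$ there is $w\in\cO_S^\times$ with $zw\equiv b\pmod{\fp^t}$.
\end{lemma}

\begin{proof}
Identify the completion of $\cO_S$ at $\fp$ with $\Z_p$. Since $|S|\ge2$, there is a unit $u\in\cO_S^\times$ of infinite order. Put $k=v_\fp(u^{p-1}-1)$, so that $1\le k<\infty$. As $p$ is odd, the powers of $u^{p-1}$ are dense in $1+p^k\Z_p$. This group contains $b/z$, so a suitable power of $u$ will serve as $w$.
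\end{proof}

\begin{lemma}\label{L:rad}
Let $\pi\in\cO_S$ be a prime element that does not divide the integer $M\ge1$, and let $\theta^M=\pi$. If $K\subset E\subset K(\theta)$ and $E/K$ is Galois of degree $e$, then $e\mid\mu$ and $E=K(\sqrt[e]{\pi})$.
\end{lemma}

\begin{proof}
By Eisenstein's criterion, $K(\theta)/K$ has degree $M$ and is totally ramified at $\pi\cO_S$. This prime is unramified in $K(\zeta_M)$, so every $M$-th root of unity in $K(\theta)$ lies in $K$. The norm of $\theta$ from $K(\theta)$ to $E$ has the form $\zeta\theta^{M/e}$ with $\zeta^M=1$. Here $\zeta\in K(\theta)$, so $\zeta\in K$ and $\theta^{M/e}\in E$. The element $\theta^{M/e}$ is a root of the irreducible polynomial $X^e-\pi$, and hence generates $E$. Since $E/K$ is Galois, $E$ contains $\zeta_e$. Therefore $\zeta_e\in K$, that is, $e\mid\mu$.
\end{proof}

\begin{definition}\label{D:E}
For a prime element $\pi\in\cO_S$, let $E_\pi$ be the largest subextension of $K(\sqrt[\mu]{\pi})/K$ in which
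\begin{itemize}
\item all primes of $\cO_S$ other than $\pi\cO_S$ are unramified, and
\item all places of $S$, and all primes of $\cO_S$ dividing $\pi-1$, split completely.
\end{itemize}
\end{definition}

\section{Proof of Theorems \ref{T:1} and \ref{T:2} in characteristic zero}\label{S:Zero}

\subsection{Main argument}
The auxiliary prime in our construction is supplied by the following statement, whose proof is postponed to Subsection~\ref{SS:order}.

\begin{thm}\label{T:order}
Let $N$ be a positive multiple of $\mu$, and let $\pi\in\cO_S$ be a prime element not dividing $N$. Let $H/K$ be a finite abelian extension, and let $\sigma\in\Gal(H/K)$ be trivial on $H\cap K(\sqrt[\mu]{\pi})$. Then there are infinitely many primes $\fq$ of $\cO_S$ such that $(\fq,H/K)=\sigma$ and the order of $\pi$ in $(\cO_S/\fq)^\times$ is prime to $N$.
\end{thm}

It yields a sufficient condition for membership in $\cP$, from which all the remaining assertions will follow.

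\begin{prop}\label{P:key}
Let $A\in\SL_2(\cO_S)$ have first row $(a,b)$ with $b\ne0$, and put $N=\mu\,\phi(b)$. Suppose that $\pi\equiv a\pmod b$ generates a $\Q$-split prime $\fp\nmid N$, and that $(b\cO_S,E_\pi/K)=1$. Then $A\in\cP$.
\end{prop}

\begin{proof}
Note that $\pi$ is prime to $b$, so the Artin symbol in the statement is defined. Let $k$ be as in Lemma~\ref{L:level}, and put
\[
H=H_{\fp^k},\qquad E=H\cap K(\sqrt[\mu]{\pi}).
\]
All primes other than $\fp$ are unramified in $E$, and all places of $S$ split completely in $E$.

\step{1}{There is an ideal $\fd$ dividing $(\pi-1)\cO_S$ such that $(\fd,E/K)=(b\cO_S,E/K)$.}
Let $D\subset\Gal(E/K)$ be generated by the elements $(\fr,E/K)$, where $\fr$ runs over the primes dividing $\pi-1$. These primes split completely in the fixed field of $D$, so this field is contained in $E_\pi$. By hypothesis, it follows that $(b\cO_S,E/K)\in D$. Thus
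\[
(b\cO_S,E/K)=\prod_{\fr\mid\pi-1}(\fr,E/K)^{j_\fr}\qquad\text{with }\ 0\le j_\fr<f_\fr,
\]
where $f_\fr$ is the order of $(\fr,E/K)$, that is, the residue degree of $\fr$ in $E$. Now $1-\pi$ is the norm of $1-\sqrt[\mu]{\pi}$ from $K(\sqrt[\mu]{\pi})$ to $K$, so it is also a norm from $E$. Hence $f_\fr$ divides the positive integer $v_\fr(\pi-1)$. Consequently $\fd=\prod_\fr\fr^{j_\fr}$ divides $(\pi-1)\cO_S$.

\step{2}{Construction of $z$.}
By Step 1, the automorphism $\sigma=(b\fd^{-1},H/K)$ is trivial on $E$. Theorem~\ref{T:order} gives a prime $\fq\nmid\pi(\pi-1)$ such that $(\fq,H/K)=\sigma$ and the order $r$ of $\pi$ modulo $\fq$ is prime to $N$. Then $(\fq\fd,H/K)=(b\cO_S,H/K)$. By \eqref{E:ray},
\[
\fq\fd=z\cO_S\qquad\text{for some }\ z\equiv b\pmod{\fp^k}.
\]

\step{3}{Construction of $c$ and $x$.}
Choose $t\ge1$ with $t\equiv1\pmod N$ and $t\equiv0\pmod r$, and put $c=\pi^t$. Since $\phi(b)\mid N$, we have $c\equiv\pi\equiv a\pmod b$. Next, $c-1$ lies in $\fq$ because $r\mid t$, and it lies in $\fd$ because $\pi-1$ does. The ideals $\fq$ and $\fd$ are coprime, so $c\equiv1\pmod z$. Finally, Lemma~\ref{L:level} gives a unit $w$ such that $x=zw$ is congruent to $b$ modulo $\fp^t=c\cO_S$. As $x\cO_S=z\cO_S$, all three congruences in \eqref{E:crit} hold, and $A\in\cP$.
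\end{proof}

\subsection{The case where $S$ contains a noncomplex place}
Let $v_0\in S$ be real or finite. If $v_0$ is real, then $\mu=2$, and we put $y=-1$. If $v_0$ is finite, let $y$ be a uniformizer of $K_{v_0}$. In both cases $X^\mu-y$ is irreducible over $K_{v_0}$.

Let $A\in\SL_2(\cO_S)$ have first row $(a,b)$ with $b\ne0$. By Lemma~\ref{L:Dir}, there is a $\Q$-split prime not dividing $\mu\,\phi(b)$ with a generator $\pi$ such that $\pi\equiv a\pmod b$ and $\pi\in y(K_{v_0}^\times)^\mu$. Then $X^\mu-\pi$ is irreducible over $K_{v_0}$, so only one place of $K(\sqrt[\mu]{\pi})$ lies above $v_0$. Since $v_0$ splits completely in $E_\pi$, we get $E_\pi=K$. Proposition~\ref{P:key} now shows that $A\in\cP$. Together with Proposition~\ref{P:five} and Section~\ref{S:Pos}, this proves Theorem~\ref{T:1}(1). \qed

\subsection{The totally imaginary case}
Now let $\cO_S=\cO_K$ be totally imaginary. We use properties (a)--(d) of Subsection~\ref{SS:six}.

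\begin{proof}[Proof of Theorem \ref{T:2}]
The second assertion follows from the first, property (c), and Corollary~\ref{C:six}. In view of Proposition~\ref{P:nec}, it remains to show that $A\in\cP$ when $\leg{b}{a}{m}=1$. We may assume that $b\ne0$.

Let $\ell$ be a prime number with $\ell m_\ell\mid\mu$. By (b) and the maximality of $m$, there are a finite place $v_\ell$ and a unit $y_{v_\ell}\in a+b\cO_{v_\ell}$ that is not $\ell m_\ell$-admissible. By (a), $v_\ell$ lies over $\ell$, so the places $v_\ell$ are distinct. For each of the other places $v\mid\mu$, choose any unit $y_v\in a+b\cO_v$ (for instance $a$ if $v\mid b$, and $1$ otherwise). The Chinese Remainder Theorem gives $s\in\cO_K$ with $a+bs\equiv y_v\pmod{\mu^3\cO_v}$ for all $v\mid\mu$. Then $a+bs$ is prime to $\mu b$. By Lemma~\ref{L:Dir}, there is a $\Q$-split prime not dividing $\mu\,\phi(b)$ with a generator
\[
\pi\equiv a+bs\pmod{\mu^3b}.
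\]
Thus $\pi\equiv a\pmod b$. By (c), for each $\ell$ as above, $\pi$ is not $\ell m_\ell$-admissible at $v_\ell$.

By Lemma~\ref{L:rad}, we have $E_\pi=K(\sqrt[e]{\pi})$ for some $e\mid\mu$. Comparing Definitions~\ref{D:m} and~\ref{D:E}, we see that $\pi$ is $e$-admissible at every $v\mid\mu$. If $e$ did not divide $m$, then $\ell m_\ell$ would divide $e$ for some $\ell$, and $\pi$ would be $\ell m_\ell$-admissible at $v_\ell$. So $e\mid m$, and
\[
E_\pi\subset K(\sqrt[m]{\pi}).
\]
If $m=1$, then $E_\pi=K$. If $m>1$, then $\leg{b}{\pi}{m}=\leg{b}{a}{m}=1$ by Lemma~\ref{L:inv}, and Lemma~\ref{L:rec} shows that $\bigl(b\cO_K,K(\sqrt[m]{\pi})/K\bigr)=1$. In both cases $(b\cO_K,E_\pi/K)=1$, so $A\in\cP$ by Proposition~\ref{P:key}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:1}\textup{(2)}]
Let $A\in\SL_2(\cO_K)$ have first row $(a,b)$. Choose $s\in\cO_K$ that is congruent to $1$ modulo the prime divisors of $\mu$ that divide $b$, and to $0$ modulo the other prime divisors of $\mu$. Then $b+as$ is prime to $\mu$, so $m(a,b+as)=1$ by (d). By Theorem~\ref{T:2},
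\[
A\begin{pmatrix}1&s\\0&1\end{pmatrix}\in\cP .
\]
Hence $\SL_2(\cO_K)=\cP\,U^+$. The inequality $\nu(\cO_K)\ge6$ is Corollary~\ref{C:six}.
\end{proof}

\subsection{Proof of Theorem \ref{T:order}}\label{SS:order}
Put $H'=H(\sqrt[\mu]{\pi})$, an abelian extension of $K$. By hypothesis, $\sigma$ extends to an automorphism $\sigma'$ of $H'$ that is trivial on $K(\sqrt[\mu]{\pi})$.

\step{1}{Choice of the action on roots of unity.}
Consider the cyclotomic character
\[
\chi=(\chi_\ell)_{\ell\mid N}\colon\ \Gal(\overline{\Q}/\Q)\to\prod_{\ell\mid N}\Z_\ell^\times .
\]
It is continuous and surjective, so it maps $\Gal(\overline{\Q}/H')$ onto an open subgroup. The extensions of $\sigma'$ to $\overline{\Q}$ therefore have as their image a nonempty open set. Such a set contains a point with no coordinate equal to $1$. Fix an extension $\tau$ of $\sigma'$ with $\chi_\ell(\tau)\ne1$ for all $\ell\mid N$. Then fix a power $M=N^j$, with $j\geq 1$, so large that
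\begin{equation}\label{E:chi}
\chi_\ell(\tau)\not\equiv1\pmod{M_\ell}\qquad\text{for all prime numbers }\ \ell\mid N .
\end{equation}

\step{2}{Choice of the action on an $M$-th root of $\pi$.}
Let $L=H'(\zeta_M)$ and $\theta^M=\pi$. Then $L/K$ is abelian and $L(\theta)/K$ is Galois. By Lemma~\ref{L:rad}, the field $L\cap K(\theta)$ is contained in $K(\sqrt[\mu]{\pi})$, so $\tau$ is trivial on it. Restriction to $L$ gives an isomorphism
\[
\Gal\bigl(L(\theta)/K(\theta)\bigr)\simeq\Gal\bigl(L/(L\cap K(\theta))\bigr).
\]
Hence there is $\rho\in\Gal(L(\theta)/K)$ that agrees with $\tau$ on $L$ and fixes $\theta$.

\step{3}{Construction of $\fq$.}
By Chebotarev's Density Theorem, there are infinitely many primes $\fq\nmid M\pi$ of $\cO_S$, unramified in $L(\theta)$, such that $\rho$ is the Frobenius automorphism of some prime $\mathfrak{Q}$ of $L(\theta)$ above $\fq$. Fix one, and let $q=|\cO_S/\fq|$. Restricting $\rho$ to $H$, we get $(\fq,H/K)=\sigma$.

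Since $\rho(\zeta_M)=\zeta_M^q$, it follows from \eqref{E:chi} that $M_\ell\nmid q-1$ for each $\ell\mid N$. Thus $(q-1)_\ell$ divides $M$ for these $\ell$, and so every $M$-th power in $(\cO_S/\fq)^\times$ has order prime to $N$. Since $\rho(\theta)=\theta$, the residue of $\theta$ modulo $\mathfrak{Q}$ lies in $\cO_S/\fq$. Therefore the residue of $\pi=\theta^M$ is such an $M$-th power. This proves Theorem~\ref{T:order}, and completes the proofs of Theorems~\ref{T:1} and~\ref{T:2}. \qed

\section{A consequence for Chevalley groups}\label{S:Chev}

Tavgen's rank reduction \cite{Tav} (see also \cite{VSS}) carries our upper bounds over to higher rank. The corresponding bound in \cite[Theorem B]{KPV} has the factor $8$, which was lowered to $7$ in \cite{KMR}. We do not claim that the bounds below are optimal in rank greater than one.

\begin{cor}
Suppose that $|S|\ge2$, and put $\nu=\nu(\cO_S)\in\{5,6\}$. Let $G$ be a simply connected Chevalley group with irreducible root system $\Phi$. Let $U_\Phi^+$ and $U_\Phi^-$ be the subgroups of $G(\cO_S)$ generated by the positive and by the negative root subgroups. Then
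\[
G(\cO_S)=U_\Phi^-\,U_\Phi^+\,U_\Phi^-\cdots\qquad(\nu\text{ factors}).
\]
In particular, every element of $G(\cO_S)$ is a product of at most $\nu\,|\Phi^+|$ root elements.
\end{cor}

\begin{proof}
Let $Y$ be the product on the right, and let $X_\beta\subset G(\cO_S)$ be the root subgroup of a root $\beta$. Fix a simple root $\alpha$, and let $V^\pm$ be generated by the $X_{\pm\beta}$ with $\beta\in\Phi^+\setminus\{\alpha\}$. Both $V^+$ and $V^-$ are normalized by $X_\alpha$ and $X_{-\alpha}$, and $U_\Phi^\pm=X_{\pm\alpha}V^\pm$. Hence
\[
Y=(X_{-\alpha}X_\alpha X_{-\alpha}\cdots)\,(V^-V^+V^-\cdots),
\]
with $\nu$ factors in each bracket. By Theorem~\ref{T:1}, the first bracket is the image of $\SL_2(\cO_S)$ under the homomorphism attached to $\alpha$, so it is a group. Thus $Y$ is stable under left multiplication by $X_{\pm\alpha}$ for every simple root $\alpha$. The group generated by these subgroups contains all root subgroups. It equals $G(\cO_S)$, by \cite{BMS,Mat} in rank at least two and by Theorem~\ref{T:1} in rank one. Since $1\in Y$, we conclude that $Y=G(\cO_S)$.
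\end{proof}

\subsection*{AI Declaration}
This manuscript, including its proofs, was prepared by an AI system.

\end{document}
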